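\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{note}{Note}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title{Coherent sheaves on K3 surfaces of algebraic dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the K3 surfaces of algebraic dimension zero up to equivalence of their categories of coherent sheaves. Two such surfaces have equivalent abelian categories exactly when their N\'eron-Severi lattices are isometric, and equivalent derived categories exactly when these lattices lie in the same genus. The derived category is generated by the points and the stable bundles of the orbifold obtained by contracting all curves, and we show that it only depends on their Mukai vectors. These vectors are then determined by passing to a projective surface.
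\end{abstract}

\maketitle

\section{Introduction}

The question of how much of a variety is remembered by its coherent sheaves goes back to Gabriel \cite{G}, who showed that a noetherian scheme $X$ can be recovered from the abelian category $\Coh(X)$. The derived category is a weaker invariant, which is well understood for K3 surfaces: two projective K3 surfaces have equivalent derived categories if and only if their transcendental lattices are Hodge isometric \cite{O}. Both statements fail for non-algebraic surfaces. Indeed, Verbitsky \cite{V} proved that all K3 surfaces of Picard number zero have equivalent categories of coherent sheaves; their derived categories were later studied in \cite{HMS}. His proof transports sheaves between the generic members of a twistor family. It therefore does not apply to surfaces that contain curves, and it does not tell us which invariants the category $\Coh(X)$ retains when the Picard number is positive.

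In this article, we answer this question for all K3 surfaces of algebraic dimension zero, that is, for those whose N\'eron-Severi lattice is negative definite. Their Picard number takes every value from $0$ to $19$, and they may contain curves. We prove that, for two such surfaces,
\[ \Coh(X)\simeq\Coh(Y)\quad\Longleftrightarrow\quad \NS(X)\cong\NS(Y), \]
and that their derived categories are equivalent if and only if $\NS(X)$ and $\NS(Y)$ are in the same genus (Theorem \ref{main}). Verbitsky's theorem for K3 surfaces is the case of the zero lattice. Neither the period nor the embedding of $\NS(X)$ in $H^2(X,\mathbb{Z})$ plays any role; in particular, one obtains equivalences between surfaces that are not joined by any deformation preserving the N\'eron-Severi lattice.

If one contracts the curves of $X$, then the derived category is generated by the points and the stable bundles of the resulting orbifold. We first show that these generators admit no higher products, so that their Mukai vectors determine the category. A proof based on simple objects and their extensions was suggested, for reflexive sheaves, in the introduction of \cite{V}. For finite collections of objects, formality results of this kind are known \cite{VdB,BZ,D}; as our collection is uncountable, we give a direct version of the usual argument with a cyclic minimal model. We must then find the Mukai vectors that occur. Existence results for bundles on non-algebraic K3 surfaces and tori were obtained in \cite{TT,KY}. The criterion needed here concerns stable orbifold bundles; it has the same shape as Crawley-Boevey's criterion for preprojective algebras \cite{CB}, and we derive it from the work of Bayer and Macr\`{\i} \cite{BM1,BM2} by means of a hyperk\"ahler rotation.

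The next section introduces the generators and describes their Mukai vectors. In the third section, we explain how equivalences are constructed from numerical data. The existence criterion is proven in the fourth section, and the last one contains the classification, together with some of its consequences.

\section{K3 surfaces and orbifold bundles}

All functors are assumed to be $\mathbb{C}$-linear. We denote by $D(X)$ the bounded derived category of $\cO_X$-modules with coherent cohomology; for a compact complex surface, it is equivalent to $D^b(\Coh(X))$ \cite{BV}. If $X$ is a K3 surface, the Mukai vector of $F\in D(X)$ is
\[ v(F)=(r,c,s):=(\operatorname{rk}F,\ c_1(F),\ \chi(F)-\operatorname{rk}F), \]
and the pairing $\langle (r,c,s),(r',c',s')\rangle:=c\cdot c'-rs'-r's$ satisfies $\langle v(F),v(F')\rangle=-\chi(F,F')$. A vector of square $-2$ is called a {\em root}. For general facts on K3 surfaces, we refer the reader to \cite{H2}.

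\subsection{The orbifold of a nef class}\label{orbifold}
Let $X$ be any K3 surface and let $\kappa\in H^{1,1}(X,\mathbb{R})$ be a nef class with $\kappa^2>0$. We fix the notation
\[ N:=\NS(X)\cap\kappa^\perp,\qquad \Lambda:=\mathbb{Z}\oplus N\oplus\mathbb{Z},\qquad \delta:=(0,0,1). \]
The lattice $N$ is negative definite, so that $\Lambda$ is even, of signature $(1,1+\operatorname{rk}N)$. The curves orthogonal to $\kappa$ can be contracted to rational double points of a normal surface $\overline X$. Let $\cX$ be the corresponding orbifold and $\Gamma_p\subset SU(2)$ its local group at a point $p$. Every root of $N$ is effective up to sign, so the root system of $N$ is the disjoint union of the root systems $R_p$ of the singular points. We use the following three facts.

\smallskip
(A1) The class $\kappa$ contains a Ricci-flat K\"ahler metric on $\cX$ \cite{KT}.

(A2) An indecomposable vector bundle on a compact K\"ahler orbifold is slope stable if and only if it has a Hermitian-Einstein metric \cite{ES,F}.

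(A3) There is an exact equivalence $D(X)\simeq D(\cX)$ that is local over $\overline X$, is the identity over the smooth locus, and preserves Euler characteristics. It takes the skyscraper sheaves of the points over $p$ precisely to the {\em clusters} at $p$, that is, to the quotients of $\cO_\cX$ that are supported at $p$ and carry the regular representation of $\Gamma_p$ \cite{KV,BKR}.
\smallskip

\begin{note}
Fact (A3) is usually stated in the algebraic setting. The kernel is the structure sheaf of the reduced fibre product of $X$ and $\cX$ over $\overline X$, and the functor is an equivalence when the adjunction maps between kernels are isomorphisms. This is a local question on $\overline X$, so the analytic statement follows from the case of $\mathbb{C}^2/\Gamma_p$.
\end{note}

From now on, we identify $D(X)$ with $D(\cX)$. The degree of a sheaf on $\cX$ with Mukai vector $(r,c,s)$ is $c\cdot\kappa$, because its determinants on $X$ and on $\cX$ agree outside the exceptional set.

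Every irreducible representation $\rho$ of $\Gamma_p$ defines a simple sheaf $\cO_p\otimes\rho$ on $\cX$, which we call a {\em point object}; let $\alpha_{p,\rho}$ be its Mukai vector. If $p$ is a smooth point, this vector is $\delta$. If $p$ is singular and $\rho\neq1$, then $\alpha_{p,\rho}=(0,c_{p,\rho},0)$ by (A3), where $c_{p,\rho}$ is in the span of $R_p$. The Koszul complex shows that the products $\langle\alpha_{p,\rho},\alpha_{p,\rho'}\rangle$ are given by minus the Cartan matrix of the McKay graph. Hence, the $c_{p,\rho}$ form a system of simple roots of $R_p$, and $\alpha_{p,1}=(0,-\theta_p,1)$, where $\theta_p$ is the highest root. By Nakayama's lemma, the clusters at $p$ are the iterated extensions $F$ of point objects at $p$ such that
\begin{equation}\label{cluster}
v(F)=\delta,\qquad \Hom(F,\cO_p\otimes\rho)=0\ \text{ for all }\rho\neq1.
\end{equation}

\subsection{Elementary objects}

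\begin{definition}
An object of $D(X)$ is {\em elementary} if it is a point object or is of the form $M[1]$, where $M$ is a slope stable vector bundle of degree zero on $\cX$. The set of isomorphism classes of elementary objects is denoted $\cS(X,\kappa)$.
\end{definition}

When $\kappa$ is ample, these are the minimal objects considered in \cite{H1}.

\begin{proposition}\label{elementary}
(i) If $S$ and $S'$ are elementary, then $\Ext^k(S,S')=0$ for $k<0$, and $\Hom(S,S')$ is $\mathbb{C}$ if $S\cong S'$ and zero otherwise.

(ii) If $G$ is a slope semistable torsion free sheaf of degree zero on $\cX$, then $G[1]$ is an iterated extension of elementary objects.

(iii) The Mukai vectors of the elementary objects generate $\Lambda$.

(iv) If $N=\NS(X)$, then the elementary objects generate $D(X)$ as a triangulated category.
\end{proposition}

\begin{proof}
If $M$ is a bundle and $P$ is a point object, then $\Ext^\ast(M,P)$ is concentrated in degree $0$ and $\Ext^\ast(P,M)$ in degree $2$. Moreover, a non-zero map between stable bundles of degree zero is an isomorphism. This gives (i). For (ii), a Jordan-H\"older filtration reduces us to the case where $G$ is stable, and we use the triangle $G^{\vee\vee}/G\to G[1]\to G^{\vee\vee}[1]$. The lattice $\Lambda$ is generated by $\delta$ and the vectors of the line bundles on $X$ with first Chern class in $N$. Up to point objects, such a line bundle is a line bundle of degree zero on $\cX$, proving (iii). Finally, if $N=\NS(X)$, then $\overline X$ has no curves and all sheaves have degree zero. Torsion sheaves on $\cX$ thus have finite length and torsion free sheaves are semistable, so (iv) follows from (ii).
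\end{proof}

By (i) and Serre duality, we have
\begin{equation}\label{ext1}
\dim\Ext^1(S,S')=\begin{cases} v(S)^2+2 & \text{if } S\cong S',\\ \langle v(S),v(S')\rangle & \text{otherwise.}\end{cases}
\end{equation}

\subsection{Positive vectors}\label{positive vectors}
Choose $\beta\in N\otimes\mathbb{Q}$ such that $0<\beta\cdot c<1$ for every positive root $c$ of $N$, and a number $a>2$. The vector $h:=(-1,\beta,(a-\beta^2)/2)$ has square $a$. We set
\[ \ell(r,c,s):=\langle h,(r,c,s)\rangle=s+\beta\cdot c-\tfrac12(a-\beta^2)r, \]
and say that $v\in\Lambda$ is {\em positive} if $v^2\geq-2$ and $\ell(v)>0$.

\begin{proposition}\label{sign}
Let $v=(r,c,s)\in\Lambda$ be non-zero, with $v^2\geq-2$. Then $\ell(v)\neq0$, and $v$ is positive if and only if either $r<0$ or $v$ is a sum of Mukai vectors of point objects. In particular, elementary objects have positive Mukai vectors.
\end{proposition}

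\begin{proof}
If $r>0$, then
\[ \ell(v)=\frac{(c+r\beta)^2-v^2}{2r}-\frac{ar}{2}\leq\frac1r-\frac{ar}{2}<0, \]
and the case $r<0$ follows by changing signs. If $r=0$, then either $v=s\delta$ or $c$ belongs to some $R_p$, in which case $v=s\alpha_{p,1}+(0,c+s\theta_p,0)$. In both cases, $v$ or $-v$ is a sum of vectors of point objects, and $\ell$ is positive on each of these.
\end{proof}

\begin{definition}\label{Sigma}
We denote by $\Sigma\subset\Lambda$ the set of positive vectors $v$ of one of the following types.

(a) $v$ is a root that is not a sum of two or more positive roots.

(b) $v^2=0$, $v$ is primitive, and $\langle v,\alpha\rangle\geq0$ for all positive roots $\alpha\in\Lambda$.

(c) $v^2>0$, $\langle v,\alpha\rangle\geq0$ for all positive roots $\alpha\in\Lambda$, and there is no $w\in\Lambda$ with $w^2=0$ and $\langle v,w\rangle=1$.
\end{definition}

The hyperplanes orthogonal to the roots divide the cone $\{x^2>0\}\subset\Lambda\otimes\mathbb{R}$ into chambers. Note that $\Sigma$ only depends on $\Lambda$ and on the chamber containing $h$.

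\section{Formality and the construction of equivalences}

In this section, we show that the category generated by the elementary objects is determined by the numbers \eqref{ext1}.

\begin{theorem}\label{formality}
Let $(X,\kappa)$ and $(X',\kappa')$ be as in section \ref{orbifold}, and let $f:\cS(X,\kappa)\to\cS(X',\kappa')$ be a bijection that preserves the Mukai pairing. Then, there is an exact equivalence between the triangulated subcategories generated by these two sets that takes every elementary object $S$ to $f(S)$.
\end{theorem}

\begin{proof}
Let $\mathcal H$ be the graded category with objects $\cS(X,\kappa)$ and morphisms $\Ext^\ast(S,S')$. It is concentrated in degrees $0$, $1$, $2$, and $\Ext^2(S,S')=0$ for $S\neq S'$. Apart from products with identities, its only non-zero products are the Serre duality pairings
\[ \Ext^1(S',S)\times\Ext^1(S,S')\longrightarrow\Ext^2(S,S)\cong\mathbb{C}, \]
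which are perfect and skew-symmetric. By choosing dual bases when $S\neq S'$ and symplectic bases when $S=S'$, we see from \eqref{ext1} that $f$ extends to an isomorphism $\mathcal H\cong\mathcal H'$. It is thus enough to prove that the subcategory generated by $\cS(X,\kappa)$ is equivalent to the homotopy category of twisted complexes over $\mathcal H$, by a functor fixing the elementary objects.

Every coherent sheaf on a compact complex surface has a finite locally free resolution \cite{Sc}. We can therefore represent each elementary object by a bounded complex of vector bundles on $X$. The Dolbeault complexes
\[ C(S,S'):=A^{0,\ast}(X,\mathcal{H}om^\ast(S,S')), \]
with their total differential $d$, form a dg category with cohomology $\mathcal H$, and its twisted complexes give the subcategory generated by $\cS(X,\kappa)$. Let $\Omega$ be a non-zero holomorphic $2$-form. For $x\in C^2(S,S)$, we set $\tau(x):=\int_X\operatorname{str}(x)\wedge\Omega$. This trace vanishes on coboundaries and on graded commutators, and it induces an isomorphism $\Ext^2(S,S)\cong\mathbb{C}$.

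Choose Hermitian metrics on all the bundles, and a Hermitian metric on $X$ for which $\Omega$ has constant length. The complexes $C(S,S')$ are elliptic, so they have Hodge decompositions. The formula $\tau(xy)=(x,\ast y)_{L^2}$ defines an antilinear isomorphism $\ast:C^j(S',S)\to C^{2-j}(S,S')$, which is a constant multiple of an isometry. By Stokes' theorem, $d^\ast(\ast y)=\pm\ast(dy)$. Hence, $\ast$ maps $\ker d$ onto $\ker d^\ast$; passing to orthogonal complements, it maps $\im d^\ast$ onto $\im d$. Consequently,
\begin{equation}\label{orthogonal}
\tau(xy)=\tau(yx)=0\quad\text{for } x\in\ker d^\ast,\ y\in\im d^\ast.
\end{equation}

We now choose decompositions $C^j=H^j\oplus dC^{j-1}\oplus K^j$, where the first two summands add up to the space of cocycles. In degree $0$, we take $H^0(S,S)=\mathbb{C}\cdot\mathrm{id}$. In degree $1$, we take $H^1$ to be the harmonic space and $K^1=\im d^\ast$. In degree $2$, we take $K^2(S,S)\subset\ker\tau$, which is possible because $\tau$ is non-zero on cocycles. The remaining choices are arbitrary. Let $\pi$ be the projection onto $H$, and let $Q$ be the inverse of $d:K\to dC$, extended by zero on $H\oplus K$. Note that $\tau\circ\pi=\tau$.

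By homotopy transfer \cite{M}, \cite[Chapter I]{Se}, the dg category is $A_\infty$-quasi-isomorphic to $\mathcal H$ endowed with the products $m_k=\pi\lambda_k$, $k\geq2$, where
\[ \lambda_k(x_1,\dots,x_k)=\sum_{i=1}^{k-1}\pm\,\mu_i(x_1,\dots,x_i)\,\mu_{k-i}(x_{i+1},\dots,x_k), \]
$\mu_1$ is the inclusion of $H$, and $\mu_i=Q\lambda_i$ for $i\geq2$. We claim that $m_k=0$ for $k\geq3$. If one of the arguments is an identity, then $\mu_2$ vanishes and, by induction, $\lambda_k$ lies in $K$ for $k\geq 3$, so that $\mu_k$ and $m_k$ vanish. Otherwise, since $m_k$ has degree $2-k$, it can only be non-zero if all its arguments have degree $1$ and its value lies in some $H^2(S,S)$. In every term of $\lambda_k$, one factor is then in $K^1$ and the other is in $H^1\oplus K^1=\ker d^\ast$. Thus $\tau(m_k)=\tau(\lambda_k)=0$ by \eqref{orthogonal}, proving the claim. As $A_\infty$-quasi-isomorphisms induce equivalences on twisted complexes \cite[Chapter I]{Se}, the theorem follows.
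\end{proof}

\section{Existence of stable bundles}

\subsection{Stability conditions}\label{stability}
In this subsection and the next, we assume that $\kappa$ is an integral class, so that $X$ is projective. Let $\operatorname{Stab}^\dagger(X)$ be the component of the space of stability conditions constructed by Bridgeland \cite{Br}. We recall the following facts, where $\sigma\in\operatorname{Stab}^\dagger(X)$ has central charge $Z$.

\smallskip
(B1) Stability of an object is an open condition, both in $\operatorname{Stab}^\dagger(X)$ and in families of objects. Given $v$, there are stability conditions $\sigma_+$, generic for $v$ and arbitrarily close to $\sigma$, such that all $\sigma_+$-stable objects of class $v$ are $\sigma$-semistable \cite[\S9]{Br}, \cite{T}.

(B2) If $\sigma_+$ is generic for $v$, then $\sigma_+$-stable objects of class $v$ exist if and only if $v^2>0$, or $v$ is primitive and $v^2\geq-2$. Those of a given phase form a smooth variety of dimension $v^2+2$, with tangent space $\Ext^1(E,E)$ at $E$ (see \cite[\S\S6--7]{BM1} and \cite[Theorem 2.15]{BM2}, which rely on work of Mukai and Yoshioka).

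(B3) If $E$ is $\sigma$-semistable and $\Ext^1(E,E)=0$, then the Mukai vectors of its stable factors are roots \cite[Lemma 6.2]{BM2}.

(B4) If $v^2>0$, $w^2=0$ and $\langle v,w\rangle=1$, then there are no stable objects of class $v$ at the generic points of the locus where $Z(v)$ and $Z(w)$ are linearly dependent over $\mathbb{R}$ \cite[Theorem 5.7]{BM2}. By (B1), there are none at any point of this locus.
\smallskip

The next construction is that of \cite[\S\S6--7]{Br}, carried out on $\cX$; see also \cite{MYY,LR}.

\begin{proposition}\label{sigma}
There is a stability condition $\sigma\in\operatorname{Stab}^\dagger(X)$ whose central charge restricts to $-\ell$ on $\Lambda$ and whose stable objects of phase $1$ are the elementary objects.
\end{proposition}

\begin{proof}
After replacing $\kappa$ by a multiple, we may take $a=\kappa^2$ in the definition of $\ell$. On the full algebraic Mukai lattice, we set
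\[ Z(v):=\langle e^{-\beta+i\kappa},v\rangle=-\ell(v)+i\,c\cdot\kappa. \]
Let $\mathcal B$ be the tilt of $\Coh(\cX)$ at slope zero. Its objects are the complexes $A$ with cohomology in degrees $-1$ and $0$ such that $H^{-1}(A)$ is torsion free with Harder-Narasimhan slopes $\leq0$, and the torsion free part of $H^0(A)$ has slopes $>0$. Then $\operatorname{Im}Z(A)\geq0$, with equality exactly when $H^0(A)$ has finite length and $H^{-1}(A)$ is zero or semistable of degree zero. By Proposition \ref{elementary} (ii), these objects form the category $\mathcal B_0$ of iterated extensions of elementary objects, on which $Z$ is negative by Proposition \ref{sign}. Hence, $Z$ is a stability function with discrete image. The Harder-Narasimhan property is proven as in \cite[Proposition 7.1]{Br}; besides discreteness, that proof only uses that coherent sheaves form a noetherian category and that a torsion free sheaf has finite colength in its double dual. We obtain a locally finite stability condition $\sigma$ whose semistable objects of phase $1$ are those of $\mathcal B_0$. By Proposition \ref{elementary} (i), the simple objects of $\mathcal B_0$ are the elementary ones.

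It remains to locate $\sigma$. A root on which $Z$ vanishes would lie in $\Lambda$, which is excluded by Proposition \ref{sign}. By \cite[Proposition 8.3]{Br}, $\sigma$ therefore deforms to stability conditions $\sigma_\varepsilon$ with central charges $Z_\varepsilon(v)=Z(v)+i\varepsilon\,\beta\cdot c$. Referring to \cite[\S\S10--11]{Br}, it suffices to show that all the skyscraper sheaves $\cO_x$, $x\in X$, are $\sigma_\varepsilon$-stable of phase $1$ for small $\varepsilon>0$.

These sheaves belong to $\mathcal B_0$, and $Z_\varepsilon(\cO_x)=-1$. If $\cO_x$ is not $\sigma_\varepsilon$-stable, there is a triangle $A\to\cO_x\to A'$ with $A,A'\neq0$ and $\operatorname{Im}Z_\varepsilon(A)\leq0$, such that the $\sigma$-semistable factors of $A$ and $A'$ have phases within $\eta$ of $1$; here $\eta$ tends to $0$ with $\varepsilon$, independently of $x$. The charges of these factors add up to $-1$, so their imaginary parts are bounded by $\tan(\pi\eta)$ in absolute value. By discreteness, they vanish when $\varepsilon$ is small. Thus $A$ and $A'$ are in $\mathcal B_0$, and both have rank zero since ranks are non-positive on $\mathcal B_0$. In other words, $A$ is a proper non-zero subsheaf of a cluster. It then only contains non-trivial representations, so that $\operatorname{Im}Z_\varepsilon(A)>0$, a contradiction.
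\end{proof}

\subsection{The projective case}

\begin{theorem}\label{projective}
Suppose that $\kappa$ is integral. Then, the set of Mukai vectors of the elementary objects is $\Sigma$. A vector $v\in\Sigma$ is the class of exactly one elementary object if it is a root, and of continuum many otherwise.
\end{theorem}

\begin{proof}
Let $\sigma$ be given by Proposition \ref{sigma}. We begin with the roots. By (B1) and (B2), a positive root is the class of an object of $\mathcal B_0$ with no self-extensions. By (B3), it is then a sum of {\em elementary roots}, that is, of roots that are classes of elementary objects. Roots of type (a) are therefore elementary. Conversely, suppose that an elementary root $v$ is a sum of two or more positive roots, and hence a sum $\sum\alpha_i$ of two or more elementary roots. Since $v^2<0$, some $\langle v,\alpha_i\rangle$ is negative, and \eqref{ext1} gives $v=\alpha_i$. This is impossible because $\ell(\alpha_i)<\ell(v)$. Uniqueness also follows from \eqref{ext1}.

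Next, let $S$ be elementary, with class $v$ of square $\geq0$. By \eqref{ext1}, $v$ has non-negative product with all elementary roots, and so with all positive roots. If $v^2=0$, then $v$ is primitive by (B1) and (B2). If $v^2>0$, then (B4) excludes the vectors $w$ of Definition \ref{Sigma} (c), since $Z$ is real on $\Lambda$. Thus $v\in\Sigma$. Moreover, by (B1) and (B2), $S$ has a neighbourhood consisting of elementary objects in a variety of dimension $v^2+2>0$. As $D(X)$ has only continuum many isomorphism classes, this gives the stated cardinality.

Finally, let $v\in\Sigma$ satisfy $v^2\geq0$, and suppose that it is not the class of an elementary object. Choose $\sigma_+$ as in (B1), and let $\mathcal M$ be the non-empty variety of $\sigma_+$-stable objects of class $v$ and phase close to $1$. Each of them is an iterated extension of at least two elementary objects. Elementary objects are parametrised by countably many algebraic families. The same is true of their iterated extensions, as one sees by stratifying the parameter spaces so that the $\Ext$ groups form vector bundles. Since $\mathbb{C}$ is uncountable, there is a smooth connected affine variety $W$, dominating a component of $\mathcal M$, such that the corresponding family $\mathcal E$ on $W\times X$ is an iterated extension of families $\mathcal E_1,\dots,\mathcal E_k$ of elementary objects, with $k\geq2$. Let $v_1,\dots,v_k$ be their classes.

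For a perfect complex $\mathcal F$ on $W\times X$, let $\varpi(\mathcal F)$ be the $2$-form on $W$ given by the component of $\operatorname{ch}_2(\mathcal F)\in H^2(W\times X,\Omega^2)$ in $H^0(W,\Omega^2_W)\otimes H^2(X,\cO_X)$. It is additive in triangles. The expression of $\operatorname{ch}_2$ in terms of the Atiyah class shows that, up to a non-zero constant, $\varpi(\mathcal F)$ is the pullback of the Serre duality pairing on $\Ext^1(\mathcal F_t,\mathcal F_t)$ by the Kodaira-Spencer map (see \cite[Chapter 10]{HL}). At a general point, $\varpi(\mathcal E)$ therefore has rank $v^2+2$, whereas $\varpi(\mathcal E_i)$ has rank at most $v_i^2+2$. Consequently,
\begin{equation}\label{rank}
v^2+2\leq\sum_{i=1}^k(v_i^2+2).
\end{equation}

Let $u_1,\dots,u_m$ be those $v_i$ that are not roots; by \eqref{rank}, $m\geq1$. Write $v=u+y$, where $u=\sum u_i$ and $y$ is the sum of the remaining $v_i$. The vectors $v$ and $u_i$ belong to $\Sigma$, so $\langle u,y\rangle$ and $\langle v,y\rangle$ are non-negative. If $e$ denotes the sum of these two numbers, then $v^2=u^2+e$, and \eqref{rank} becomes
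\begin{equation}\label{tree}
2\sum_{i<j}\langle u_i,u_j\rangle+e\leq2(m-1).
\end{equation}
Since $v$ and the $u_i$ lie in the same half of the cone $\{x^2\geq0\}$, the product of any two of them is non-negative, and it only vanishes if they are proportional and isotropic.

Suppose that $u^2=0$. Then all the $u_i$ are equal to one primitive isotropic vector $w$, and $m\langle w,v\rangle=\langle u,y\rangle\leq e\leq2(m-1)$. If $\langle w,v\rangle=1$, then $v^2=e>0$, contradicting $v\in\Sigma$. Hence, $\langle w,v\rangle=0$, so $v$ is isotropic and, being primitive, is equal to $w$. But $\ell(v)>\ell(w)$ because $k\geq2$.

We thus have $u^2>0$ and $v^2>0$. Consider the graph on $\{1,\dots,m\}$ in which $i\neq j$ are joined when $\langle u_i,u_j\rangle>0$. It is connected, for otherwise all the $u_i$ would be proportional and isotropic. By \eqref{tree}, it is a tree, the products along its edges are equal to $1$, and $e=0$. It follows that $\langle v,y\rangle=y^2=0$, so $y=0$ since $v^\perp$ is negative definite. Hence, $m=k\geq2$. If $i$ is a leaf of the tree, then $\langle u_i,v-u_i\rangle=1$, and the Hodge index inequality gives $u_i^2\,(v-u_i)^2\leq1$. As $\Lambda$ is even, one of $u_i$ and $v-u_i$ is isotropic. Its product with $v$ is $1$, which again contradicts $v\in\Sigma$.
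\end{proof}

\subsection{Surfaces of algebraic dimension zero}
Assume now that $X$ has algebraic dimension zero, so that $\NS(X)$ is negative definite \cite[Chapter 17]{H2}. Let $P\subset H^2(X,\mathbb{R})$ be the plane spanned by $\operatorname{Re}\Omega$ and $\operatorname{Im}\Omega$. Since $\NS(X)^\perp$ has three positive directions, it contains an integral class $H$ such that $P+\mathbb{R}H$ is positive definite of dimension $3$. Let $\kappa$ be the projection of $H$ to $P^\perp$. It is orthogonal to all curves, so it is nef after a change of sign if necessary, and $N=\NS(X)$. We write $\cS(X):=\cS(X,\kappa)$.

\begin{theorem}\label{existence}
The conclusions of Theorem \ref{projective} hold for $\cS(X)$. Moreover, there is a projective K3 surface $X'$, with an integral nef class $\kappa'$ of positive square, and a bijection $\cS(X)\to\cS(X',\kappa')$ that preserves the Mukai pairing.
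\end{theorem}

\begin{proof}
The metric (A1) is hyperk\"ahler, and the classes of its K\"ahler forms span $P+\mathbb{R}\kappa=P+\mathbb{R}H$. Let $\cX'$ be the same Riemannian orbifold, with the complex structure whose K\"ahler class is a positive multiple of $H$. The minimal resolution $X'$ of its underlying surface has trivial canonical bundle and $b_1=0$, so it is a K3 surface. Being orthogonal to the exceptional curves, $H$ comes from $H^2(\overline X,\mathbb{Q})$. A positive multiple of it therefore pulls back to an integral $(1,1)$-class $\kappa'$ on $X'$, of positive square, which is zero on the exceptional curves and positive on all others. Thus $X'$ is projective, $\kappa'$ is nef, and $\cX'$ is the orbifold of $(X',\kappa')$.

By (A2), the stable bundles of degree zero on either $\cX$ or $\cX'$ correspond to the irreducible unitary connections with anti-self-dual curvature. Isomorphism classes correspond to gauge equivalence classes, because holomorphic maps between such bundles are parallel. The point objects are indexed on both sides by the pairs $(p,\rho)$. We thus obtain a bijection $\cS(X)\to\cS(X',\kappa')$.

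This bijection preserves the Euler form. Indeed, $\chi(M,M')$ is the index of the Dirac operator coupled to the connection on $M^\vee\otimes M'$; the number $\chi(M,\cO_p\otimes\rho)$ is the multiplicity of $\rho$ in the fibre $M_p$; and the form on point objects is given by the McKay graphs. None of these depends on the complex structure.

By Proposition \ref{elementary} (iii), $\Lambda$ is the quotient of the free abelian group on $\cS(X)$ by the radical of the Euler form, and similarly for the lattice $\Lambda'$ of $(X',\kappa')$. The bijection therefore induces an isometry $\Lambda\cong\Lambda'$. This isometry preserves the classes of the point objects, and so also the rank $r=-\langle v,\delta\rangle$. By Proposition \ref{sign}, it preserves positivity and identifies the two sets $\Sigma$. We conclude by applying Theorem \ref{projective} to $X'$.
\end{proof}

\section{Classification of the categories}

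\subsection{Abelian and derived equivalence}
We are now in a position to prove the main result.

\begin{theorem}\label{main}
Let $X$ and $Y$ be K3 surfaces of algebraic dimension zero. Then:

(i) The categories $\Coh(X)$ and $\Coh(Y)$ are equivalent if and only if the lattices $\NS(X)$ and $\NS(Y)$ are isometric.

(ii) There is an exact equivalence $D(X)\simeq D(Y)$ if and only if $\NS(X)$ and $\NS(Y)$ are in the same genus.
\end{theorem}

\begin{proof}
We use subscripts to distinguish the data attached to the two surfaces. Suppose that $g:\Lambda_X\to\Lambda_Y$ is an isometry that preserves positivity. Then $g(\Sigma_X)=\Sigma_Y$, and Theorem \ref{existence} provides a bijection $f:\cS(X)\to\cS(Y)$ such that $v(f(S))=g(v(S))$. By Theorem \ref{formality} and Proposition \ref{elementary} (iv), any such bijection is induced by an exact equivalence
\[ \Psi_f:D(X)\longrightarrow D(Y). \]

Let us start with (ii). The lattice $\Lambda_X$ is the sum of $\NS(X)$ and a hyperbolic plane, so $\Lambda_X\cong\Lambda_Y$ if and only if $\NS(X)$ and $\NS(Y)$ are in the same genus \cite[Corollaries 1.9.4 and 1.13.4]{N}. Since $\Lambda_X$ is the quotient of the Grothendieck group of $D(X)$ by the radical of the Euler form, this condition is necessary. Conversely, the group generated by $-1$ and the reflections in the roots acts transitively on the chambers of $\Lambda_Y$. If the two lattices are isometric, there is thus an isometry taking $h_X$ into the chamber of $h_Y$. It preserves positivity, and therefore gives an equivalence.

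We turn to (i). By Serre duality, the Euler form of two sheaves is
\[ \chi(F,G)=\dim\Hom(F,G)-\dim\Ext^1(F,G)+\dim\Hom(G,F). \]
An equivalence $\Coh(X)\simeq\Coh(Y)$ hence induces an isometry $\Lambda_X\cong\Lambda_Y$. This isometry preserves $\delta$, which is the class of the simple objects, and so it identifies the lattices $\delta^\perp/\mathbb{Z}\delta$. These are the N\'eron-Severi lattices.

Conversely, consider an isometry $\NS(X)\to\NS(Y)$. After composing it with an element of the Weyl group, we may assume that it matches the systems of simple roots $\{c_{p,\rho}\}$. It then matches the singular points $p$ and the highest roots $\theta_p$. Its extension $g:\Lambda_X\to\Lambda_Y$, which is the identity on the components $r$ and $s$, therefore matches the vectors of the point objects, and takes those of the trivial representations to one another. By Proposition \ref{sign}, $g$ preserves positivity, so we have an equivalence $\Psi_f$. By (A3) and the description \eqref{cluster} of clusters, $\Psi_f$ induces a bijection between the skyscraper sheaves of $X$ and those of $Y$, including the ones supported on the curves.

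Now, a complex $F$ on $X$ has no cohomology in positive degrees if and only if $\Hom(F,\cO_x[j])=0$ for all $x\in X$ and $j<0$. Consequently, $\Psi_f$ identifies the subcategories $D^{\leq0}$ of the standard t-structures on $X$ and $Y$. It then identifies their right orthogonals $D^{\geq1}$, and restricts to an equivalence $\Coh(X)\simeq\Coh(Y)$.
\end{proof}

\subsection{Some consequences}

\begin{corollary}
Let $X$ be a K3 surface of algebraic dimension zero. Then:

(i) There are continuum many pairwise non-isomorphic K3 surfaces $Y$ such that $\Coh(Y)\simeq\Coh(X)$.

(ii) Every permutation of the points of $X$ that do not lie on a curve is induced by an autoequivalence of $\Coh(X)$.

(iii) The category $D(X)$ is equivalent to a full triangulated subcategory of the derived category of a projective K3 surface.
\end{corollary}

\begin{proof}
The periods orthogonal to $\NS(X)$ form a non-empty open subset of a smooth quadric of dimension $20-\operatorname{rk}\NS(X)\geq1$. Outside countably many hyperplane sections, they are periods of K3 surfaces with N\'eron-Severi lattice $\NS(X)$. As each surface has only countably many markings, this proves (i). For (ii), we take $g$ to be the identity in the above proof and let $f$ permute the elementary objects of class $\delta$. Part (iii) follows from Theorems \ref{existence} and \ref{formality}.
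\end{proof}

\begin{remark}
The two equivalence relations of Theorem \ref{main} are distinct. For example, $E_8(-1)^{\oplus2}$ and $D_{16}^+(-1)$ are both N\'eron-Severi lattices of K3 surfaces; they are in the same genus but are not isometric. Furthermore, let $T$ and $T'$ be non-isometric even positive definite lattices of rank $3$ in the same genus. Embed $T$ primitively in the K3 lattice, with orthogonal complement $N$. Since $T$ and $T'$ have the same discriminant form, $N$ also has an embedding with complement $T'$. This gives surfaces with equivalent categories of coherent sheaves whose transcendental lattices are not even abstractly isometric.
\end{remark}

\begin{note}
A Fourier-Mukai equivalence induces a Hodge isometry of transcendental lattices, so the equivalences $\Psi_f$ are in general not of this type. We do not claim that they respect tensor products. Finally, the proof does not apply in algebraic dimension one, where the curves cannot all be contracted.
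\end{note}

\begin{thebibliography}{MYY}
\bibitem[BM1]{BM1} A. Bayer and E. Macr\`{\i}, {\em Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. {\bf 27} (2014).
\bibitem[BM2]{BM2} A. Bayer and E. Macr\`{\i}, {\em MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. {\bf 198} (2014).
\bibitem[BV]{BV} A. Bondal and M. Van den Bergh, {\em Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. {\bf 3} (2003).
\bibitem[Br]{Br} T. Bridgeland, {\em Stability conditions on K3 surfaces}, Duke Math. J. {\bf 141} (2008).
\bibitem[BKR]{BKR} T. Bridgeland, A. King and M. Reid, {\em The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. {\bf 14} (2001).
\bibitem[BZ]{BZ} N. Budur and Z. Zhang, {\em Formality conjecture for K3 surfaces}, Compos. Math. {\bf 155} (2019).
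\bibitem[CB]{CB} W. Crawley-Boevey, {\em Geometry of the moment map for representations of quivers}, Compositio Math. {\bf 126} (2001).
\bibitem[D]{D} B. Davison, {\em Purity and 2-Calabi-Yau categories}, Invent. Math. {\bf 238} (2024).
\bibitem[ES]{ES} P. Eyssidieux and F. Sala, {\em Instantons and framed sheaves on K\"ahler Deligne-Mumford stacks}, Ann. Fac. Sci. Toulouse Math. {\bf 27} (2018).
\bibitem[F]{F} M. Faulk, {\em Hermitian-Einstein metrics on stable vector bundles over compact K\"ahler orbifolds}, arXiv:2202.08885.
\bibitem[G]{G} P. Gabriel, {\em Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France {\bf 90} (1962).
\bibitem[H1]{H1} D. Huybrechts, {\em Derived and abelian equivalence of K3 surfaces}, J. Algebraic Geom. {\bf 17} (2008).
\bibitem[H2]{H2} D. Huybrechts, {\em Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.
\bibitem[HL]{HL} D. Huybrechts and M. Lehn, {\em The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
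\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`{\i} and P. Stellari, {\em Stability conditions for generic K3 categories}, Compos. Math. {\bf 144} (2008).
\bibitem[KV]{KV} M. Kapranov and E. Vasserot, {\em Kleinian singularities, derived categories and Hall algebras}, Math. Ann. {\bf 316} (2000).
\bibitem[KT]{KT} R. Kobayashi and A. Todorov, {\em Polarized period map for generalized K3 surfaces and the moduli of Einstein metrics}, T\^ohoku Math. J. {\bf 39} (1987).
\bibitem[KY]{KY} K. Kurihara and K. Yoshioka, {\em Holomorphic vector bundles on non-algebraic tori of dimension 2}, Manuscripta Math. {\bf 126} (2008).
\bibitem[LR]{LR} B. Lim and F. Rota, {\em Characteristic classes and stability conditions for projective Kleinian orbisurfaces}, Math. Z. {\bf 300} (2022).
\bibitem[M]{M} S. Merkulov, {\em Strong homotopy algebras of a K\"ahler manifold}, Internat. Math. Res. Notices (1999).
\bibitem[MYY]{MYY} H. Minamide, S. Yanagida and K. Yoshioka, {\em The wall-crossing behavior for Bridgeland's stability conditions on abelian and K3 surfaces}, J. Reine Angew. Math. {\bf 735} (2018).
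\bibitem[N]{N} V. Nikulin, {\em Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. {\bf 14} (1980).
\bibitem[O]{O} D. Orlov, {\em Equivalences of derived categories and K3 surfaces}, J. Math. Sci. {\bf 84} (1997).
\bibitem[Sc]{Sc} H.-W. Schuster, {\em Locally free resolutions of coherent sheaves on surfaces}, J. Reine Angew. Math. {\bf 337} (1982).
\bibitem[Se]{Se} P. Seidel, {\em Fukaya categories and Picard-Lefschetz theory}, European Math. Soc., 2008.
\bibitem[TT]{TT} A. Teleman and M. Toma, {\em Holomorphic vector bundles on non-algebraic surfaces}, C. R. Math. Acad. Sci. Paris {\bf 334} (2002).
\bibitem[T]{T} Y. Toda, {\em Moduli stacks and invariants of semistable objects on K3 surfaces}, Adv. Math. {\bf 217} (2008).
\bibitem[VdB]{VdB} M. Van den Bergh, {\em Calabi-Yau algebras and superpotentials}, Selecta Math. {\bf 21} (2015).
\bibitem[V]{V} M. Verbitsky, {\em Coherent sheaves on general K3 surfaces and tori}, Pure Appl. Math. Q. {\bf 4} (2008).
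\end{thebibliography}

\end{document}
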